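\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,times}

\newcommand{\diam}{{\rm diam}}
\newcommand{\um}{{\rm UM}}
\newcommand{\cost}{{\rm cost}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newenvironment{restate}[1]{\par\medskip\noindent{\bf Theorem~\ref{#1}.}\itshape}{\par\medskip}

\newcommand{\ThmThreshold}{For every $0<\e\le1$,
\[ \psi_\um(2+\e)\ge 2^{-15}\e . \]
The subspace can be found deterministically in polynomial time.}
\newcommand{\ThmLarge}{For every real $t>1$ and
$\alpha=2t\left(\frac{t}{t-1}\right)^{t-1}<2et$, a subspace witnessing
$\psi_\um(\alpha)\ge1-1/t$ can be found deterministically in polynomial time.}
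\newcommand{\ThmUpper}{For every $\alpha\ge2$,
\[ \bar\psi_\um(\alpha)\le\min\left\{1-\frac2\alpha,\ \ \log_4\frac\alpha2,\ \
1-\frac{1+\ln4}{\alpha}\left(1-\frac2\alpha\right)\right\}. \]
In particular $R_\um(2,n)=n^{o(1)}$.}

\begin{document}

\title{Metric Ramsey Theorems of Optimal Order\\ Down to the Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The metric Ramsey problem asks how large a subspace of an $n$-point metric space
can always be embedded in an ultrametric with a given distortion. We show that at
distortion $2+\e$ the answer is $n^{\Theta(\e)}$. The previous lower bounds, due
to Bartal, Linial, Mendel and Naor and to Naor and Tao, had an exponent of order
$\e/\log(1/\e)$, and Naor and Tao asked whether the true exponent tends to zero.
It follows that the least distortion guaranteeing a subspace of size $n^{1-1/t}$
is $2+\Theta(t-1)$, uniformly over all real $t>1$.

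Our constructions are deterministic. For every $t$ we obtain distortion below
$2et$, which improves Bartal's deterministic bound $8t$ and matches the
randomized bound of Naor and Tao. We also prove that the distortion must be at
least $2t$, and more than $2.38t$ when $t$ is large.
\end{abstract}

\section{Introduction}

Ultrametrics are among the simplest metric spaces. They are described by trees
and embed isometrically in Euclidean space, and many algorithmic problems are
easier on them. Metric Ramsey theory, which goes back to Bourgain, Figiel and
Milman \cite{BFM86}, asks how much of an arbitrary finite metric space must be
discarded before what remains is close to an ultrametric.

Bartal, Linial, Mendel and Naor \cite{BLMN05} found a phase transition at
distortion $2$. Below it only logarithmically many points can be guaranteed, and
above it polynomially many. For large distortion the order of the exponent is
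known: $n^{1-1/t}$ points can be kept with distortion $O(t)$ \cite{MN07}, and
Bartal \cite{B21} gave a deterministic construction with distortion $8t$ for
integers $t\ge2$. Near the transition the order of the exponent was not known.
In this paper we determine it.

\begin{itemize}
\item {\bf The Metric Ramsey Theorem near Distortion 2:} Our main result is that
every $n$-point metric space has a subspace of size $n^{\Omega(\e)}$ that embeds
in an ultrametric, and so in Euclidean space, with distortion $2+\e$. Both
\cite{BLMN05} and Naor and Tao \cite{NT12} obtained the exponent
$\Omega(\e/\log(1/\e))$. Naor and Tao also showed that their bound is the best
that their scale-oblivious fragmentation method can give.

\item {\bf Upper Bounds:} We construct spaces in which every subspace that embeds
in an ultrametric with distortion $\alpha\ge2$ has at most $n^{1-2/\alpha+o(1)}$
points. Hence the exponent at distortion $2+\e$ is $\Theta(\e)$. This answers the
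question of \cite{NT12} whether it tends to zero, and it shows that no polynomial
bound holds at distortion exactly $2$. The earlier upper bound was
$O(n^{1-c/\alpha})$ for an unspecified constant $c>0$ \cite{BBM06,BLMN05}. We also
show that the natural guess $1-2/\alpha$ for the exact exponent is false, both
near $2$ and for large $\alpha$.

\item {\bf Deterministic Constructions:} The main construction is deterministic.
Its first step is a derandomization of \cite{NT12}, which by itself finds
$n^{1-1/t}$ points with distortion below $2et$ for every real $t>1$. This improves
the deterministic bounds $8t$ of \cite{B21} and $8t-2$ of \cite{ACEFN18}.

\item {\bf Stable Measures:} Suppose the space is already arranged in a tree of
cells. To reach distortion $2+\e$ in a cell, we keep points in a ball of radius
$r$ and separate those in different children by $r/(1+\e/2)$. At this accuracy the
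choice interacts with the next $\log(1/\e)$ levels of the tree, and giving up
those levels costs a logarithmic factor. We avoid giving them up by finding a
measure on a ball for which every slightly smaller ball is covered by few cells.
If some smaller ball is not so covered, we move to it and lose a little at each
depth. After $1/\e$ moves these losses would be too large. However, everything
lost below depth $j$ is recovered by adding the diameter of a depth-$j$ cell to
the radius. We do this on the schedule of a binary counter, which makes both the
losses and the enlargements summable over $j$.
\end{itemize}

\subsection{Further Related Work}

The closest work is \cite{NT12}, which has the best previous existence bound for
every distortion above $2$. Lemmas~\ref{lem:decomp} and~\ref{lem:hierarchy} below
are its fragmentation and random shift arguments, made deterministic by carving
one ball at a time as in \cite{B21}. Weighted Ramsey functions, the plan of first
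finding a coarse hierarchy and then refining it, and the separate treatment of
two heavy children come from \cite{BBM06,BLMN05}. The sparsity condition in our
induction is in the spirit of the ultrametric skeletons of Mendel and Naor
\cite{MN13}, which Mendel \cite{M26} recently strengthened using the decomposition
of \cite{B21}. Our use of flows on a tree is the discrete form of Frostman's
lemma. The upper bounds combine random Ramsey graphs \cite{E47}, which also
underlie the bounds below distortion $2$ in \cite{BLMN05}, with the sunflower
argument of Erd\H{o}s and Rado \cite{ER60} and a count modeled on the Singleton
bound for codes.

The construction of \cite{ACEFN18} also controls distances from the subspace to
all other points. We do not obtain this property, and it is impossible for
subspaces of polynomial size when the distortion is below $3$ \cite{NT12}.

\subsection{Preliminaries}

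All metric spaces are finite, and $B(v,r)$ is the closed ball. We call a subspace
$S$ of $(X,d)$ \emph{$\alpha$-ultrametric} if there is an ultrametric $\rho$ on
$S$ with $d\le\rho\le\alpha d$. Equivalently, $S$ embeds in an ultrametric with
distortion at most $\alpha$.

``Polynomial time'' means polynomial in $n$, in $1/\e$ where it appears, and in
the logarithm of the aspect ratio. Real arithmetic, powers and logarithms have
unit cost.

\subsection{Metric Ramsey Theorems}

We use the notation of \cite{BLMN05,B21}. For $w:X\to(0,\infty)$ and
$S\subseteq X$, write $w(S)=\sum_{x\in S}w(x)$ and
$w^\psi(S)=\sum_{x\in S}w(x)^\psi$.

\begin{definition}[Ramsey functions]
$R_\um(\alpha,n)$ is the largest $k$ such that every $n$-point metric space has an
$\alpha$-ultrametric subspace with $k$ points. $\psi_\um(\alpha)$ is the supremum
of the $\psi\in[0,1]$ such that every weighted metric space $(X,w)$ has an
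$\alpha$-ultrametric subspace $S$ with $w^\psi(S)\ge w(X)^\psi$. Finally,
\[ \bar\psi_\um(\alpha)=\limsup_{n\to\infty}\frac{\ln R_\um(\alpha,n)}{\ln n}. \]
\end{definition}

Taking $w\equiv1$ gives $R_\um(\alpha,n)\ge n^{\psi_\um(\alpha)}$, so
$\psi_\um\le\bar\psi_\um$. Our main theorem is the following.

\begin{theorem}[Metric Ramsey Theorem near Distortion 2]\label{thm:threshold}
\ThmThreshold
\end{theorem}

In the next theorem the bound is that of \cite{NT12}. Only the deterministic
construction is new.

\begin{theorem}\label{thm:large}
\ThmLarge
\end{theorem}

\subsection{Upper Bounds}

\begin{theorem}\label{thm:upper}
\ThmUpper
\end{theorem}

The second bound is smaller than the first for $2<\alpha<4$, and the third is
smaller than the first for $\alpha\ge13$. Together, the three theorems give the
order of the optimal distortion over the whole range.

\begin{corollary}\label{cor:range}
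For real $t>1$, let $\alpha(t)$ be the infimum of the $\alpha$ such that
$R_\um(\alpha,n)\ge n^{1-1/t}$ for all $n$. Then
\[ 2+2(t-1)\ \le\ \alpha(t)\ \le\ \min\{2et,\ 2+2^{17}(t-1)\}. \]
\end{corollary}
\begin{proof}
The lower bound follows from the first bound of Theorem~\ref{thm:upper}, and
$\alpha(t)\le 2et$ from Theorem~\ref{thm:large}. If $t-1\le2^{-15}$, apply
Theorem~\ref{thm:threshold} with $\e=2^{15}(t-1)$. Otherwise
$2et\le2+2^{17}(t-1)$.
\end{proof}

We do not determine the leading constants. Those in Theorem~\ref{thm:threshold}
are not optimized, so it improves on \cite{NT12} only when $\e$ is very small.
As $t\to\infty$ we do not improve the existence bound $2et$. There our results
place the limit points of $\alpha(t)/t$ between $1+\ln4\approx2.39$ and
$2e\approx5.44$.

\section{Notation}

For sets $U,V$, let $d(U,V)$ be the least distance between a point of $U$ and a
point of $V$. For a function $f$ on points, $f(U)=\sum_{x\in U}f(x)$.

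\subsection{Ultrametrics and Hierarchies}

\begin{lemma}\label{lem:glue}
Let $S$ be a disjoint union of $\alpha$-ultrametric sets $S_1,\dots,S_k$. If
$\diam(S)\le\alpha\, d(S_i,S_j)$ for all $i\ne j$, then $S$ is
$\alpha$-ultrametric.
\end{lemma}
\begin{proof}
Truncate the ultrametric of each $S_i$ at $\diam(S)$, and give points in different
parts the distance $\diam(S)$.
\end{proof}

\begin{definition}
A \emph{$(\lambda,C)$-hierarchy} on $Y$ consists of scales
$\Delta_l=\Delta_0\lambda^{-l}$ and partitions $\PP_0=\{Y\},\PP_1,\dots$, each
refining the previous one and eventually consisting of singletons. Every cell of
$\PP_l$ has diameter at most $\Delta_l$, and distinct cells of $\PP_{l+1}$ are at
distance greater than $\Delta_l/C$.
\end{definition}

A space with such a hierarchy is $C$-ultrametric: put $\rho(x,y)=\Delta_l$ for the
last $l$ at which $x\neq y$ share a cell.

Cells of different levels are regarded as distinct even when they are equal as
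sets. A cell $Z\in\PP_l$ has \emph{scale} $\Delta_l$. Its \emph{$j$-cells} are the
cells of $\PP_{l+j}$ contained in it, and its \emph{children} are its $1$-cells.
For $x\in Z$, the $j$-cell containing $x$ is $Z_j(x)$.

\section{Ramsey Decomposition}

\begin{lemma}\label{lem:decomp}
Let $(X,w)$ be a weighted metric space, $Z\subseteq X$, $0<a<b$ and
$f:Z\to(0,\infty)$. Put $g(x)=f(x)\,w(B(x,b))/w(B(x,a))$. In polynomial time one
can find disjoint sets $P_1,\dots,P_k\subseteq Z$, each inside a ball of radius
$a$, such that $d(P_i,P_j)>b-a$ for $i\ne j$ and $\sum_ig(P_i)\ge f(Z)$.
\end{lemma}
\begin{proof}
For every nonempty $U\subseteq Z$,
\[ \sum_{v\in X}w(v)\,g(U\cap B(v,a))=\sum_{x\in U}f(x)\,w(B(x,b))
=\sum_{v\in X}w(v)\,f(U\cap B(v,b)). \]
So some $v$ has $g(U\cap B(v,a))\ge f(U\cap B(v,b))>0$. Starting from $U=Z$, find
such a $v$, output $U\cap B(v,a)$, remove $B(v,b)$ from $U$, and repeat until $U$
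is empty.
\end{proof}

\begin{lemma}\label{lem:hierarchy}
Let $1<\gamma<\lambda$, $\lambda\ge2$ and $\beta=\ln\gamma/\ln\lambda$. Given
$(X,w)$, one can find in polynomial time a subspace $Y$ with
$w^{1-\beta}(Y)\ge w(X)^{1-\beta}$ and a
$\bigl(\lambda,\frac{2\lambda}{\gamma-1}\bigr)$-hierarchy on $Y$.
\end{lemma}
\begin{proof}
Assume $|X|>1$. For $\xi\in[0,1)$ let $a_l=\diam(X)\lambda^{\xi-l}$ and
\[ f_l(x)=w(x)^{1-\beta}\prod_{i>l}\frac{w(B(x,a_i))}{w(B(x,\gamma a_i))}. \]
The intervals $(a_i,\gamma a_i]$ are disjoint. If $\xi$ is uniform, a given number
lies in one of them with probability at most $\beta$. The jumps of
$r\mapsto\ln w(B(x,r))$ add up to $\ln(w(X)/w(x))$, so by Jensen's inequality the
expectation of $f_0(x)$ is at least $w(x)^{1-\beta}(w(x)/w(X))^\beta$. Hence some
$\xi$ has $f_0(X)\ge w(X)^{1-\beta}$. As a function of $\xi$, $f_0(X)$ is
piecewise constant with $O(n^2)$ pieces, so such a $\xi$ is found by enumeration.

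Let $X$ be the only cluster of level $0$. To obtain the clusters of level $l$,
apply Lemma~\ref{lem:decomp} to each cluster of level $l-1$, with $a=a_l$,
$b=\gamma a_l$ and $f=f_{l-1}$. Then $g=f_l$. By induction, the clusters of level
$l$ have total $f_l$-weight at least $w(X)^{1-\beta}$, diameters at most $2a_l$,
and mutual distances greater than $(\gamma-1)a_l$. Once $\gamma a_l$ is below the
least distance in $X$, the clusters are singletons and $f_l=w^{1-\beta}$. Let $Y$
be their union, restrict all clusters to $Y$, and put $\Delta_l=2a_l$.
\end{proof}

\subsection{Stable Measures}\label{sec:stable}

Here and in the proof of Theorem~\ref{thm:threshold}, $(Y,w)$ is a weighted space
with a $(16,5)$-hierarchy and $0<\e\le1$. Let $N=2^m$ be the power of two with
$6/\e\le N<12/\e$, and put
\[ K=1+\frac\e2,\qquad \eta=\frac1{16N},\qquad \theta=\frac\eta{11}. \]
Note that $K^N\ge(3/2)^{\e N}>8$.

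Fix a cell $Z$ of scale $\Delta$. For a $j$-cell $Q$ of $Z$ and $i\le j$, let
$Q^{(i)}$ be the $i$-cell containing $Q$. Define
\[ \omega(Q)=\frac{w(Q)}{w(Z)},\qquad
\pi(Q)=\prod_{i=1}^j\omega(Q^{(i)})^{-\eta},\qquad
\ell_Z(x)=\frac14\sum_{j\ge1}2^{-j}\ln\frac1{\omega(Z_j(x))}. \]
The quantity $\ell_Z(x)$ is the loss that we allow at $Z$.

\begin{lemma}\label{lem:stable}
Given a probability measure $\mu$ on $Z$, one can find in polynomial time a radius
$r$ and a probability measure $\nu$ on $Z$, supported in a ball of radius $r$,
with the following properties.
\begin{enumerate}
\item[(a)] $\nu(x)\le\mu(x)e^{\ell_Z(x)/2}$ for all $x\in Z$.
\item[(b)] For every $y\in Z$, the set $(Z\cap B(y,r/K))\setminus Z_1(y)$ is
covered by a family $\C(y)$ of $j$-cells, with $j$ ranging over $1,\dots,m$, such
that $\sum_{Q\in\C(y)}\nu(Q)\pi(Q)\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0\le s<N$ define the counters $n_i(s)=s\bmod 2^{m+1-i}$ for $1\le i\le m$,
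and $n_i(s)=0$ for $i>m$. For $s\ge1$, let $j(s)\in\{1,\dots,m\}$ be such that $s$
is an odd multiple of $2^{m-j(s)}$. Then
\begin{equation}\label{eq:counter}
n_i(s)=n_i(s-1)+1\ \text{ for } i\le j(s),\qquad n_i(s)=0\ \text{ for } i>j(s).
\end{equation}
Define the radii $r_0=\Delta$ and $r_s=r_{s-1}/K+16^{-j(s)}\Delta$. Exactly
$2^{j-1}$ values of $s$ have $j(s)=j$, and $\sum_{j\geq1}2^{j-1}16^{-j}=1/14$.
Therefore
\begin{equation}\label{eq:last}
r_{N-1}/K\le\Delta K^{-N}+\Delta/14<\Delta/5.
\end{equation}
At stage $s$, a $j$-cell $Q$ with $j\ge1$ has \emph{capacity}
\[ c_s(Q)=\mu(Q)\prod_{i=1}^j\omega(Q^{(i)})^{-\eta\,n_i(s)}. \]
We maintain a probability measure $\nu$ that is supported in a ball of radius
$r_s$ and satisfies $\nu(Q)\le c_s(Q)$ for all such $Q$. Since
$\eta\,n_i(s)\le2^{-i}/8$, this condition for singleton cells implies (a). At
stage $0$ we take $\nu=\mu$.

If $s=N-1$, stop with $r=r_s$. By \eqref{eq:last}, property (b) holds with every
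$\C(y)$ empty.

Otherwise let $j=j(s+1)$. For each $y\in Z$, consider the tree rooted at $Z$ that
consists of the $i$-cells meeting $B(y,r_s/K)$, for $i\le j$. Give the edge
entering $Q$ the capacity $c_{s+1}(Q)$. By \eqref{eq:counter}, this equals
$c_s(Q)\pi(Q)\ge\nu(Q)\pi(Q)$. Compute the maximum flow from the root to the
$j$-cells. If it is less than $1$ for every $y$, then the minimum cuts are
families $\C(y)$ as in (b), and we stop with $r=r_s$.

If some $y$ admits a flow of value $1$, define $\nu'$ by spreading the flow that
enters each $j$-cell over that cell in proportion to $\mu$. The $j$-cells have
diameter at most $16^{-j}\Delta$, so $\nu'$ is supported in $B(y,r_{s+1})$. It
respects $c_{s+1}$ on the $i$-cells with $i\le j$. A deeper cell $Q$ either has
$\nu'(Q)=0$ or satisfies
\[ \nu'(Q)=\nu'(Q^{(j)})\frac{\mu(Q)}{\mu(Q^{(j)})}
\le c_{s+1}(Q^{(j)})\frac{\mu(Q)}{\mu(Q^{(j)})}=c_{s+1}(Q), \]
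because $n_i(s+1)=0$ for $i>j$. We replace $\nu$ by $\nu'$ and go to stage $s+1$.
\end{proof}

\section{Metric Ramsey Theorems}

\begin{restate}{thm:large}\ThmLarge\end{restate}
\begin{proof}
Apply Lemma~\ref{lem:hierarchy} with $\gamma=t/(t-1)$ and $\lambda=\gamma^t>e$.
Then $\beta=1/t$ and $2\lambda/(\gamma-1)=2t\gamma^{t-1}$.
\end{proof}

\subsection{Distortion Close to 2}

We keep the setting of Section~\ref{sec:stable}. For a cell $Z$, a point $x\in Z$
and a set $A\subseteq Z$, define the total remaining loss and the discounted mass
\[ L_Z(x)=\sum_{i\ge0}\ell_{Z_i(x)}(x),\qquad
M_Z(A)=\sum_{x\in A}\sqrt{w(x)}\,e^{-L_Z(x)}. \]
By telescoping,
$\sum_{i\ge0}\ln\bigl(w(Y_i(x))/w(Y_{i+j}(x))\bigr)\le j\ln(w(Y)/w(x))$. Since
$\sum_jj2^{-j}=2$, this gives $L_Y(x)\le\frac12\ln(w(Y)/w(x))$, and hence
\begin{equation}\label{eq:mass}
M_Y(Y)\ge\sqrt{w(Y)}.
\end{equation}
We call $S\subseteq Z$ \emph{sparse in $Z$} if, for every $j\ge0$, the $j$-cells
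$Q$ of $Z$ that meet $S$ satisfy $\sum_Q(w(Q)/w(Z))^\eta\le2^j$.

\begin{proposition}\label{prop:main}
For every cell $Z$ and every nonempty $A\subseteq Z$, there is a
$(2+\e)$-ultrametric set $S\subseteq A$ that is sparse in $Z$ and satisfies
$w^{\theta/2}(S)\ge M_Z(A)^\theta$.
\end{proposition}
\begin{proof}
We use induction from the bottom of the hierarchy. If $Z$ is a singleton, then
$L_Z=0$ and we take $S=Z$.

Otherwise, let $\Delta$ be the scale of $Z$. For $x\in A$ put
\[ \mu(x)=\frac{\sqrt{w(x)}\,e^{-L_Z(x)}}{M_Z(A)},\qquad
p(x)=\mu(x)e^{\ell_Z(x)}. \]
Thus $\mu$ is a probability measure supported on $A$, and $M_P(A')=p(A')M_Z(A)$
for every child $P$ and every $A'\subseteq A\cap P$.

We will choose distinct children $P_1,\dots,P_k$ and nonempty sets
$A_i\subseteq A\cap P_i$. Let $S_i\subseteq A_i$ be given by the induction
hypothesis in $P_i$, and let $S=\bigcup_iS_i$. It suffices to ensure that
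\begin{enumerate}
\item[(i)] $\sum_ip(A_i)^\theta\ge1$;
\item[(ii)] $\sum_i\omega(P_i)^\eta\le2$;
\item[(iii)] $\diam(S)\le(2+\e)\,d(S_i,S_{i'})$ for $i\ne i'$.
\end{enumerate}
Indeed, (i) gives the weight bound, (ii) gives sparsity, and (iii) gives the
distortion by Lemma~\ref{lem:glue}.

Let $\mu_1\ge\mu_2$ be the two largest $\mu$-masses of children, with $\mu_2=0$ if
there is only one child.

\medskip\noindent{\bf Case 1: $\mu_1^\theta+\mu_2^\theta\ge1$.}
Take these two children, or only the first if $\mu_2=0$, with $A_i=A\cap P_i$.
Then (i) holds because $p\ge\mu$, and (ii) is clear. For (iii) we have
$\diam(S)\le d(S_1,S_2)+\Delta/8$ and $d(S_1,S_2)>\Delta/5$.

\medskip\noindent{\bf Case 2: $\mu_1^\theta+\mu_2^\theta<1$.}
Let $\delta=\mu_2^\theta$. Then $0<\delta<1/2$, and
$1-\mu_1\ge1-\mu_1^\theta>\delta$. Call a child $P$ \emph{small} if
$\omega(P)\le\sqrt{\mu_2}$. Fewer than $\mu_2^{-1/2}$ children are not small, so
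their total $\mu$-mass is at most $\mu_1+\sqrt{\mu_2}\le\mu_1+\delta^2$. The small
children therefore have $\mu$-mass at least $\delta-\delta^2\ge\delta^2$. Every
small child satisfies
\begin{equation}\label{eq:small}
\omega(P)^{2\theta}\le\delta<\tfrac12,\qquad\text{and so}\qquad
\omega(P)^\eta=\omega(P)^{11\theta}\le\omega(P)^\theta/32.
\end{equation}

Apply Lemma~\ref{lem:stable} to $\mu$ conditioned on the small children, obtaining
$r$, $\nu$ and the families $\C(y)$. The support of $\nu$ lies in $A$ and in the
small children. For $x\in A$ in a small child $P$, property (a) and
\eqref{eq:small} give $\nu(x)\le\mu(x)\omega(P)^{-4\theta}e^{\ell_Z(x)/2}$. Also
$e^{\ell_Z(x)/2}\ge\omega(P)^{-1/8}$ and $8\theta\le1/8$. Therefore
\begin{equation}\label{eq:four}
p(x)\ge\nu(x)\,\omega(P)^{4\theta-1/8}\ge\nu(x)\,\omega(P)^{-4\theta}\ge4\nu(x).
\end{equation}

\emph{Good points.} Let $\cost(Q)=\nu(\{y:Q\in\C(y)\})$, and let
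\[ \sigma(x)=\sum_{j=1}^m\cost(Z_j(x))\,\pi(Z_j(x)). \]
By property (b),
\[ \sum_x\nu(x)\sigma(x)=\sum_y\nu(y)\sum_{Q\in\C(y)}\nu(Q)\pi(Q)\le1. \]
Hence $G=\{x:\nu(x)>0,\ \sigma(x)\le4\}$ has $\nu(G)\ge3/4$.

Let $P$ be a small child, and let $S'\subseteq G\cap P$ be sparse in $P$. We claim
that
\begin{equation}\label{eq:kill}
\nu(\{y\in Z\setminus P:\ d(y,S')\le r/K\})\le8\,\omega(P)^\eta.
\end{equation}
For each such $y$, some cell of $\C(y)$ meets $S'$. So the left side is at most
the total cost of the $j$-cells of $Z$ that meet $S'$, over $1\le j\le m$. Such a
cell $Q$ contains a point of $G$, and thus
\[ \cost(Q)\le\frac4{\pi(Q)}\le4\,\omega(P)^{\eta(j-1)}\omega(Q)^\eta
=4\,\omega(P)^{\eta j}\left(\frac{w(Q)}{w(P)}\right)^\eta. \]
Now $Q$ is a $(j-1)$-cell of $P$. By sparsity, the total cost is at most
$\sum_{j\ge1}4\,\omega(P)^{\eta j}2^{j-1}$. Since $\omega(P)^\eta\le1/4$, this
proves \eqref{eq:kill}.

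\emph{Selection.} Start with $U=G$. As long as $\nu(U)\ge1/4$ and the children
chosen so far have $\sum\omega(P_i)^\eta<1/32$, do the following.
\begin{enumerate}
\item Choose a child $P_i$ with $\nu(U\cap P_i)\ge\omega(P_i)/4$. One exists
because the values of $\omega$ on the children add up to $1$. It is small because
it meets $G$.
\item Put $A_i=U\cap P_i$, and obtain $S_i$ from the induction hypothesis.
\item Remove from $U$ the set $A_i$ and all points within distance $r/K$ of $S_i$.
\end{enumerate}
Condition (ii) follows from the stopping rule. The sets $S_i$ lie in one ball of
radius $r$ and are more than $r/K$ apart, so (iii) holds because $2K=2+\e$.

It remains to check (i). Suppose first that $\sum_i\omega(P_i)^\eta\ge1/32$ at the
end. By \eqref{eq:four} we have $p(A_i)\ge\omega(P_i)$, and \eqref{eq:small} gives
\[ \sum_ip(A_i)^\theta\ge\sum_i\omega(P_i)^\theta
\ge32\sum_i\omega(P_i)^\eta\ge1. \]
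Otherwise $\nu(U)<1/4$ at the end. By \eqref{eq:kill}, the removed points outside
$\bigcup_iA_i$ have $\nu$-mass less than $8/32=1/4$. Thus $\sum_i\nu(A_i)>1/4$. By
\eqref{eq:four} we get $\sum_ip(A_i)>1$, which implies (i) since $\theta\le1$.
\end{proof}

\begin{restate}{thm:threshold}\ThmThreshold\end{restate}
\begin{proof}
Given $(X,w_0)$, apply Lemma~\ref{lem:hierarchy} with $\gamma=8$ and $\lambda=16$,
so that $\beta=3/4$ and $2\lambda/(\gamma-1)<5$. We get a subspace $Y$ with a
$(16,5)$-hierarchy, on which $w=w_0^{1/4}$ satisfies $w(Y)\ge w_0(X)^{1/4}$.
Proposition~\ref{prop:main} with $A=Z=Y$, together with \eqref{eq:mass}, gives a
$(2+\e)$-ultrametric set $S$ with
\[ w_0^{\theta/8}(S)=w^{\theta/2}(S)\ge w(Y)^{\theta/2}\ge w_0(X)^{\theta/8}. \]
Here $\theta/8=1/(1408N)>2^{-15}\e$. The recursion visits each cell at most once,
and each visit solves at most $Nn$ flow problems on trees.
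\end{proof}

\section{Upper Bounds}

A \emph{submeasure} on a finite set $\Omega$ is a monotone, subadditive set
function $\kappa$ with $\kappa(\emptyset)=0$. We also require $\kappa(T)>0$ for
$T\ne\emptyset$. The next lemma turns submeasures into metric spaces with no large
ultrametric subspace.

\begin{lemma}\label{lem:submeasure}
Let $\kappa$ be a submeasure on $\Omega$, and let $K\ge1$ and $\beta\geq0$.
Suppose that for every linear order on $\Omega$ there is a set $I$ with
$|I|\ge\beta|\Omega|$ such that
\begin{equation}\label{eq:order}
K\kappa(I\cap T)<\kappa(T)\quad\text{for every nonempty initial segment }T.
\end{equation}
Then $\bar\psi_\um(2K)\le1-\beta$.
\end{lemma}
\begin{proof}
Let $m=|\Omega|$, let $q$ be a large integer, and let $k=\lceil C\ln q\rceil$. The
positive constants $C,c,c'$ depend only on $m$.

\emph{The space.} Let $\Gamma$ be a random graph on $\Omega\times[q]$ with edge
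probability $1/2$. We want the following property: among any $k$ disjoint nonempty
vertex sets of size at most $m$, some two are completely joined, and some two have
no edge between them. It fails with probability at most
\[ 2(mq+1)^{mk}\bigl(1-2^{-m^2}\bigr)^{\binom k2}, \]
which tends to $0$ as $q\to\infty$ if $C$ is large.

Identify $x\in[q]^\Omega$ with the vertex set $\{(i,x_i):i\in\Omega\}$, and let
$X$ consist of those $x$ that are cliques. Put $c=2^{-\binom m2-1}$. The expected
size of $X$ is $2cq^m$ and $|X|\le q^m$, so $|X|\ge cq^m$ with probability at least
$c$. Fix a graph $\Gamma$ with both properties.

Join $x,y\in X$ by an edge of length $\kappa(\{i:x_i\ne y_i\})$ whenever $x\cup y$
is a clique. Let $d$ be the shortest path distance, truncated at
$2\kappa(\Omega)$.

\emph{Sunflowers.} A \emph{sunflower with support $T\ne\emptyset$} is a set of $k$
points of $X$ that agree outside $T$ and pairwise differ in every coordinate of
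$T$. The \emph{petal} of such a point $x$ is $\{(i,x_i):i\in T\}$. Some two petals
are completely joined, so the sunflower contains a pair at distance at most
$\kappa(T)$.

It also contains a pair at distance at least $2\kappa(T)$. To see this, take $x,y$
with no edge between their petals, and any path from $x$ to $y$. Let $z$ be the
first point on the path that avoids the petal of $x$, and let $z'$ be its
predecessor. The clique $z'\cup z$ meets the petal of $x$, so it avoids the petal
of $y$. Thus $z$ differs from both $x$ and $y$ in every coordinate of $T$. By
subadditivity, each of the two parts of the path has length at least $\kappa(T)$.

\emph{Subcubes.} A \emph{subcube with free set $W$} is obtained by fixing the
coordinates outside $W$. Suppose that $F\subseteq X$ lies in such a subcube, that
$W\ne\emptyset$, and that $F$ contains no sunflower with support $W$. A maximal set
of points of $F$ that pairwise differ throughout $W$ then has fewer than $k$
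elements, and every point of $F$ agrees with one of them somewhere in $W$. So $F$
is covered by at most $km$ subcubes with one fewer free coordinate. We will iterate
this step, which produces at most $\Lambda=(km)^m$ subcubes.

Let $S\subseteq X$ carry an ultrametric $\rho$ with $d\le\rho\le2Kd$. For each
positive value $\tau$ of $\kappa$, the relation $\rho\le2K\tau$ partitions $S$ into
\emph{$\tau$-classes}. They have two properties.
\begin{enumerate}
\item[(A)] Each $\tau$-class is covered by at most $\Lambda$ subcubes whose free
sets $T$ have $\kappa(T)\le K\tau$. Indeed, the class has diameter at most
$2K\tau$, so it contains no sunflower with $\kappa(T)>K\tau$.
\item[(B)] If $\kappa(W)\le\tau$, then a subcube with free set $W$ meets at most
$\Lambda$ of the $\tau$-classes. Indeed, pick one point of the subcube from each
class that meets it. These points are more than $\tau$ apart, so they contain no
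sunflower, and the iteration covers them by $\Lambda$ singletons.
\end{enumerate}

\emph{Counting.} Fix the covers in (A). For each $x\in S$ and each $\tau$, choose a
subcube containing $x$ from the cover of its $\tau$-class. By the pigeonhole
principle there is $S'\subseteq S$ with $|S'|\ge c'|S|$ on which the free set
$T_\tau$ of this subcube depends only on $\tau$. By (A) and (B):
\begin{enumerate}
\item[(C)] If $\kappa(W)\le\tau$ and $i\notin T_\tau$, then $x_i$ takes at most
$\Lambda^2$ values as $x$ ranges over the points of $S'$ in any one subcube with
free set $W$.
\end{enumerate}

The sets $T'_\tau=\bigcap_{\tau'\ge\tau}T_{\tau'}$ form a chain. Order $\Omega$ so
that they are initial segments, and let $I=\{i_1<\dots<i_s\}$ satisfy
\eqref{eq:order}. Fix $j\le s$, and put $W_j=\{i_1,\dots,i_j\}$ and
$\tau=\kappa(W_j)$. The initial segment $T$ ending at $i_j$ has
$\kappa(T)>K\tau\ge\kappa(T'_\tau)$. Hence $i_j\notin T'_\tau$, that is,
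$i_j\notin T_{\tau'}$ for some $\tau'\ge\tau$. By (C), the coordinates of $x\in S'$
outside $W_j$ leave at most $\Lambda^2$ possibilities for $x_{i_j}$.

Now specify $x\in S'$ by its coordinates outside $I$, followed by
$x_{i_s},\dots,x_{i_1}$. This gives
$|S'|\le q^{m-s}\Lambda^{2s}\le q^{(1-\beta)m+o(1)}$. Given $n$, take
$q=\lceil(n/c)^{1/m}\rceil$ and pass to any $n$-point subspace of $X$.
\end{proof}

\begin{restate}{thm:upper}\ThmUpper\end{restate}
\begin{proof}
We apply Lemma~\ref{lem:submeasure} with $K=\alpha/2$ to three submeasures.

\medskip\noindent{\bf First bound.} Let $|\Omega|=m$ and $\kappa(T)=|T|$. Let $I$
consist of the elements in positions $\lfloor Kj\rfloor+1\le m$, for $j\ge1$. Then
\eqref{eq:order} holds and $|I|\ge m/K-1$. Let $m\to\infty$.

\medskip\noindent{\bf Second bound.} We may assume $K<4$. Let $|\Omega|=m$ and
$\kappa(T)=4^{|T|/m}$ for $T\ne\emptyset$. This is subadditive because
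$4^a+4^b\ge4^{(1+a+b)/2}\ge4^{\min\{1,a+b\}}$. Let $I$ consist of all but the first
$\lfloor m\log_4K\rfloor+1$ elements. Then \eqref{eq:order} holds. Let
$m\to\infty$.

\medskip\noindent{\bf Third bound.} Fix $0<\zeta<1/2$ and an integer $b\geq2$ such
that $p=-\ln(1-1/b)\le\zeta/K$. Let $\Omega=[b]^M$ with the uniform probability
measure $\mu$. Below, $o(1)$ refers to $M\to\infty$ and is uniform over linear
orders. For $J\subseteq[M]$ let $W_J=\{z:z_j=1\text{ for some }j\in J\}$, so that
$\mu(W_J)=1-e^{-p|J|}$. Define the submeasure
\[ \kappa(A)=\min_{J\subseteq[M]}\bigl(p|J|+2\mu(A\setminus W_J)\bigr). \]
Then $\kappa(T)\ge F(\mu(T))$, where
\[ F(x)=\min_{u\ge0}\bigl(u+2(x-1+e^{-u})_+\bigr)=
\begin{cases}-\ln(1-x),&x\le1/2,\\ \ln2+2x-1,&x\ge1/2.\end{cases} \]
Let $g(x)=1/(2-2x)$ on $[0,\frac12]$ and $g(x)=1+g(x-\frac12)$ on $(\frac12,1]$.
The function $g$ is increasing and at most $2$, and
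\[ 2\int_{(x-1/2)_+}^xg=F(x),\qquad \int_0^1g=\frac12+\ln2. \]
Put $h(x)=\lfloor(1-\zeta)g(x)/(Kp)\rfloor$ for $x>\zeta$, and $h(x)=0$ otherwise.
This is a nondecreasing step function bounded by $H=\lfloor2/(Kp)\rfloor$, and it
does not depend on $M$.

Fix a linear order on $\Omega$. We claim that there are distinct
$j_1,\dots,j_H\in[M]$ such that the sets $O_i=W_{\{j_1,\dots,j_i\}}$ satisfy
\begin{equation}\label{eq:equi}
\mu(O_i\cap T)=\mu(O_i)\mu(T)+o(1)
\end{equation}
for all $0\le i\le H$ and all initial segments $T$. Take $\lfloor M/H\rfloor$
disjoint groups of $H$ indices as candidates. For fixed $i$, the sets $O_i$ from
different groups are independent. By Bessel's inequality, for fixed $i$ and $T$ at
most $\delta^{-2}$ groups have an error greater than $\delta$. To get error
$O(\delta)$ for all $T$ it is enough to check $O(1/\delta)$ segments. So for every
$\delta>0$ a suitable group exists once $M$ is large, which proves the claim.

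Let $x(z)$ be the measure of the initial segment ending at $z$, and let
$I=\{z:z\in O_{h(x(z))}\}$. Consider a nonempty initial segment $T$ of measure $x$.
If $x\le\zeta$, then $I\cap T$ is empty and \eqref{eq:order} holds. Otherwise put
$y=(x-\frac12)_+$ and use $J=\{j_1,\dots,j_{h(y)}\}$ in the definition of $\kappa$.
The points of $I$ with $x(z)\le y$ lie in $W_J$, and
$\mu(O_i\setminus O_{i'})\le p(i-i')$ for $i\ge i'$. So \eqref{eq:equi} gives
\begin{align*}
\kappa(I\cap T)&\le p\,h(y)+2p\int_y^x\bigl(h(u)-h(y)\bigr)\,du+o(1)\\
&=2p\int_y^xh+o(1)\ \le\ \frac{(1-\zeta)F(x)}K+o(1).
\end{align*}
The equality holds because either $x-y=1/2$ or $h(y)=0$. Since $F(x)\ge\zeta$,
condition \eqref{eq:order} follows for large $M$.

Finally, $ph\le2/K$, so \eqref{eq:equi} also gives
\[ \mu(I)=\int_0^1\bigl(1-e^{-ph}\bigr)+o(1)
\ge\left(1-\frac1K\right)\frac{\frac12+\ln2-O(\zeta)}K-o(1). \]
Let $M\to\infty$ and then $\zeta\to0$, and substitute $K=\alpha/2$.
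\end{proof}

\end{document}
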